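\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bdiv}{\overline{\operatorname{div}}\,}
\newcommand{\bcurl}{\overline{\operatorname{curl}}\,}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\sX}{\mathscr{X}}
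\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sZ}{\mathscr{Z}}

\begin{document}

\begin{abstract}
We construct periodic solutions of the 3D incompressible Euler equations with any prescribed positive $C^2$ kinetic energy and with modulus of continuity $h^{1/3}|\log h|^B$, where $B$ is an absolute constant. Their local energy defect is a bounded function.
\end{abstract}

\title[Dissipative Euler flows near the Onsager endpoint]{Dissipative Euler flows within a power of the logarithm of the Onsager endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\T^3=(\R/2\pi\Z)^3$. Our main result is the following.

\begin{theorem}\label{t:main}
There is an absolute constant $B$ with the following property. For every positive $e\in C^2([0,1])$ there is a continuous distributional solution $(v,p)$ on $\T^3\times[0,1]$ of
\begin{equation}\label{e:Euler}
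\partial_tv+\div(v\otimes v)+\nabla p=0,\qquad \div v=0,
\end{equation}
such that
\begin{equation}\label{e:energy}
\int|v|^2(x,t)\,dx=e(t)\qquad\text{for all }t\in[0,1]
\end{equation}
and, with a constant $C$ depending on $e$,
\begin{equation}\label{e:modulus}
|v(x,t)-v(x',t')|\le Ch^{1/3}|\log h|^{B}\quad\text{if }|x-x'|+|t-t'|\le h\le\tfrac12 .
\end{equation}
Moreover, the local energy defect
\begin{equation}\label{e:defect}
D:=-\partial_t\frac{|v|^2}{2}-\div\Big(\Big(\frac{|v|^2}{2}+p\Big)v\Big)
\end{equation}
belongs to $L^\infty(\T^3\times(0,1))$.
\end{theorem}

A strictly decreasing $e$ gives dissipative solutions. If the power of the logarithm is left free, the same construction identifies all the positive energy profiles which can occur.

\begin{theorem}\label{t:profiles}
For a positive function $e$ on $[0,1]$ the following are equivalent.
\begin{itemize}
\item[(i)] There is a continuous solution of \eqref{e:Euler} which satisfies \eqref{e:energy}, and \eqref{e:modulus} for some $B,C\geq 0$.
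\item[(ii)] There are $B',C\ge0$ such that $|e(t)-e(t')|\le Ch|\log h|^{B'}$ whenever $|t-t'|\le h\le\frac12$.
\end{itemize}
\end{theorem}

\subsection{Onsager's conjecture}
Onsager \cite{Onsager} predicted that the H\"older exponent $\frac13$ is the threshold for the conservation of energy. Conservation above the threshold is due to Eyink \cite{Eyink} and to Constantin, E and Titi \cite{CET}.

Continuous solutions with a prescribed positive smooth energy were first constructed by De Lellis and Sz\'ekelyhidi \cite{DS}, and Theorem \ref{t:main} is a refinement of their theorem. After the exponents below $\frac1{10}$ and $\frac15$ had been reached (see \cite{DS2,BDIS}), Isett \cite{Isett} obtained non-conservative solutions with any exponent below $\frac13$, using the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DaS}. Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} prescribed the energy in the same range, and De Rosa and Tione \cite{DT} treated H\"older continuous profiles.

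\subsection{The endpoint}
The result closest to ours is again due to Isett \cite{IsettEnd}. He constructs nonzero solutions with compact support in time and with spatial modulus of continuity
\begin{equation}\label{e:Isett}
h^{1/3}\exp\Big(C\sqrt{|\log h|\,\log|\log h|}\Big).
\end{equation}
To our knowledge this was the best modulus known for a non-conservative solution. Theorem \ref{t:main} replaces the exponential in \eqref{e:Isett} by a power of $|\log h|$, and it prescribes the energy as well. In the opposite direction, solutions with modulus $o(h^{1/3})$ conserve energy, by the theorem of Cheskidov, Constantin, Friedlander and Shvydkoy \cite{CCFS}. Hence Theorem \ref{t:main} is false for every $B<0$, and \eqref{e:modulus} is optimal up to the value of $B$. We do \emph{not} settle the case $B=0$, which is the endpoint form of Onsager's conjecture. Our $B$ is very large.

The defect \eqref{e:defect} was introduced by Duchon and Robert \cite{DR}. It is bounded for every $C^{1/3}$ solution (cf.\ \cite{IsettEnd}), so in this respect our solutions have the endpoint behaviour with no loss. We make no claim about the sign of $D$. For solutions with $D\ge0$ see \cite{DK}, for H\"older exponents below $\frac17$, and \cite{GKN}, for $L^3$-based spaces.

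\subsection{Comments on the proof}
As in \cite{DS}, the solution is a limit of smooth fields $v$ which solve the equations up to a Reynolds stress $R$. The following comments are informal.

{\bf 1)} If $S$ is the size of $\nabla v$ and $\delta$ that of $R$, the exponent $\frac13$ corresponds to $S\delta$ staying bounded. A scheme which multiplies $S\delta$ by a fixed constant larger than $1$ at each step loses a factor $\exp(c\sqrt{|\log h|})$, however the scales are chosen. The need for a constant tending to $1$ is pointed out in \cite{IsettEnd}, following \cite{IO}. We obtain the factor $1+C\eps$, with a ratio of consecutive scales which is only a power of $\eps$. The quantity we control is the pointwise matrix product $(\nabla v)R$, whose trace is the energy flux.

{\bf 2)} We keep $\nabla v$ close, at every point, to a shear $A=u\otimes n$ with $u\perp n$. A plane wave $af(\lambda\kappa\cdot x)$ with $\kappa\perp a,u$ is not deformed by this shear, and its only error is the lift-up force $fAa$. If $f=F'$, this force is balanced by a stress $R'$ with $R'\kappa=-\lambda^{-1}FAa$. The new gradient $\lambda f'a\otimes\kappa$ is again a shear, and its product with $R'$ has norm $|Ff'|\,|A(a\otimes a)|$. We choose $f$ of mean square $1$ with $|Ff'|\le1+C\eps$. Plane waves on a linear flow are classical, see \cite{CC}. Waves adapted to a background flow are also used to produce a stress in recent blow-up constructions, see \cite{LR}.

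{\bf 3)} The waves must have disjoint supports, fill nearly all of space-time, and live much longer than $1/S$. The idea of separating waves in time, at the price of a corrector, comes from the gluing of \cite{Isett}, the temporal correctors of \cite{CL} and the Newton iteration of Giri and Radu \cite{GR}. Those devices act on times shorter than $1/S$. We place the waves in thin travelling layers parallel to the shear. The corrector is then nearly a shear flow itself, and it can be computed locally over long times.

{\bf 4)} Material derivatives are estimated separately from spatial ones, as in \cite{IsettReg,Isett}; see \cite{GS} for a recent calculus of this kind. We propagate Gevrey bounds for all of them. The iteration then needs neither mollification of $(v,R)$ nor singular integrals.

\section{Setup and plan of the paper}

We write $(\nabla v)_{ij}=\partial_jv_i$, $(a\otimes b)_{ij}=a_ib_j$ and $D_t=\partial_t+v\cdot\nabla$. Matrices carry the operator norm. The set of \emph{shears} is
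\[
\cN=\{u\otimes n:\ |n|=1,\ u\cdot n=0\}.
\]
Given a finite family of vector fields, called \emph{letters}, a \emph{word} $X_I$ is a composition of $|I|$ of them, in any order. All fixed cut-off functions and mollifiers are taken of Gevrey class $2$, that is, their $m$-th derivatives are bounded by $C^{m+1}m!^2$.

\begin{definition}
A smooth vector field $v$ and a smooth symmetric matrix field $R$ on $\T^3\times\R$ solve the \emph{Euler--Reynolds system} if, for some smooth $p$,
\begin{equation}\label{e:ER}
\partial_tv+\div(v\otimes v+R)+\nabla p=0,\qquad\div v=0 .
\end{equation}
We set $\cE(v,R)(t)=\fint(|v|^2+\tr R)\,dx$.
\end{definition}

We fix once and for all
\[
k=2000,\qquad N=50k,\qquad J=4N .
\]
One more absolute constant, a large integer $\nu$, is chosen at the end of the proof.

\begin{definition}\label{d:type}
Let $0<\eps<\frac12$ and $S,\delta>0$, and put
\[
\eta=\eps^\nu,\qquad\tau=\eta^{-k}S^{-1},\qquad\ell=\eta^{-N/2}\delta^{1/2}S^{-1}.
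\]
A solution of \eqref{e:ER} is \emph{of type} $(\eps,S,\delta)$ if $\ell\le1$ and the following hold everywhere. First,
\begin{gather}
\delta\,\Id\le R\le\eps^{-10}\delta\,\Id,\label{e:H1}\\
|(\nabla v)R|\le S\delta,\label{e:H2}\\
\operatorname{dist}(\nabla v,\cN)\le\tau^{-1}.\label{e:H3}
\end{gather}
Second, every nonempty word in the letters $\tau D_t,\ell\partial_1,\ell\partial_2,\ell\partial_3$ satisfies
\begin{equation}\label{e:H4}
\begin{aligned}
|X_IR|&\le\delta\,|I|!^2,\\
|X_Iv|&\le S\ell\,|I|!^2\quad\text{if $X_I$ contains a spatial letter.}
\end{aligned}
\end{equation}
\end{definition}

Observe that \eqref{e:H1} and \eqref{e:H2} imply $|\nabla v|\le S$. Both theorems rest on the following proposition.

\begin{proposition}\label{p:iterate}
There are absolute constants $\nu$, $C_0$ and $\bar\eps>0$ with the following property. Let $(v,R)$ be of type $(\eps,S,\delta)$ with $\eps\le\bar\eps$. Let
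\begin{equation}\label{e:new}
\tfrac\eps2\le\eps'\le\eps,\qquad S'=\eta^{-N-2}S,\qquad(1+C_0\eps)S\delta\le S'\delta'\le2S\delta,
\end{equation}
and let $g:\R\to\R$ satisfy
\begin{equation}\label{e:g}
|g^{(m)}|\le\delta'(\eta^{k+1}S')^m\,m!^2\qquad\text{for all }m\ge0 .
\end{equation}
Then there is a solution $(v',R')$ of type $(\eps',S',\delta')$ such that
\begin{equation}\label{e:step}
|v'-v|\le\eta^{-1}\sqrt\delta,\qquad\cE(v',R')=\cE(v,R)+\eps^{-7}\delta'+g .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:profiles}]
We treat Theorem \ref{t:main} (case I) and the implication (ii)$\Rightarrow$(i) (case II) together. Divide $e$ by $(2\pi)^3$ and extend it to $\R$, between two positive constants, keeping a bounded second derivative in case I and the modulus (ii) in case II. In this proof $C$ may depend on $e$. In Steps 1 and 2 it does not depend on the large integer $q_0$.

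\medskip
{\bf Step 1. Parameters.} Let $\eps_q=(q+q_0)^{-2}$, $\eta_q=\eps_q^\nu$ and
\begin{align*}
\Pi_q&=\eta_0^{-4N}\prod_{i<q}(1+C_0\eps_i),&\varpi(t)&=t^2&&\text{in case I},\\
\Pi_q&=\eta_q^{-4N}\eps_q^{-B'},&\varpi(t)&=t|\log t|^{B'}&&\text{in case II}.
\end{align*}
In case I the sequence $\Pi_q$ is bounded. Set
\[
\delta_0=\tfrac16\inf e,\qquad S_0=\Pi_0/\delta_0,\qquad S_{q+1}=\eta_q^{-N-2}S_q,\qquad\delta_q=\Pi_q/S_q .
\]
For large $q_0$, consecutive parameters satisfy \eqref{e:new}, and we have $\eta_q^{-4N}\le CS_q$ and $\log S_q\le\eps_q^{-1}$. The numbers $t_q=\eta_q^{-k-2}/S_q$ decrease, and $t_q\le\eta_q^{3N}$. In both cases it follows that $\varpi(t_q)\le\eta_q^{3N}\Pi_{q+1}t_q\le\eta_q\delta_{q+1}$.

Let $e_q$ be the mollification of $e$ at scale $t_q$ with an even nonnegative kernel, and let $g_q=e_{q+1}-e_q$. The usual mollification estimates give
\[
|g_q^{(m)}|\le C^{m+1}m!^2\,\varpi(t_q)\,t_{q+1}^{-m}\le\delta_{q+1}(\eta_q^{k+1}S_{q+1})^m\,m!^2 .
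\]

{\bf Step 2. Iteration.} Let
\[
v_0=0,\qquad R_0=\frac13\Big(e_0(t)-\sum_{q\geq 0}\eps_q^{-7}\delta_{q+1}\Big)\Id .
\]
The sum tends to $0$ as $q_0\to\infty$, and $|(\tau_0\partial_t)^me_0|\le C(C\eta_0^2)^mm!^2$. So this solution is of type $(\eps_0,S_0,\delta_0)$ for large $q_0$, which we now fix. Proposition \ref{p:iterate}, applied with $g=g_q$, gives solutions $(v_q,R_q)$ of type $(\eps_q,S_q,\delta_q)$. They converge uniformly to a pair $(v,0)$, with
\[
|v-v_q|\le2\eta_q^{-1}\sqrt{\delta_q},\qquad\fint|v|^2\,dx=e_0+\sum_qg_q=e .
\]
The pressures $p_q=-\Delta^{-1}\div\div(v_q\otimes v_q+R_q)$ converge in $L^\infty_tL^2_x$ to $p=-\Delta^{-1}\div\div(v\otimes v)$, and $(v,p)$ solves \eqref{e:Euler}.

\medskip
{\bf Step 3. Regularity.} For small $h$ let $q\geq 1$ be the first index with $S_q\ge h^{-2/3}$. Then $q\le C|\log h|$, and for $|x-x'|\le h$
\[
|v(x,t)-v(x',t)|\le S_qh+4\eta_q^{-1}\sqrt{\delta_q}\le\big(\eta_q^{-N-2}+4\eta_q^{-1}\Pi_q^{1/2}\big)h^{1/3}.
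\]
Thus $v$ has spatial modulus $C\Omega(h)$, where $\Omega(h)=h^{1/3}(1+|\log h|)^B$. In case I we can take $B=2\nu(N+2)$.

The Littlewood--Paley pieces of $v$ and of $v\otimes v$ at frequency $2^j$ are therefore bounded by $C\Omega(2^{-j})$. By \eqref{e:Euler}, those of $\partial_tv$ are bounded by $C2^j\Omega(2^{-j})$, and the mean of $v$ is constant. Hence
\[
|v(x,t+h)-v(x,t)|\le C\sum_{j\ge0}\min(1,2^jh)\,\Omega(2^{-j})\le C\Omega(h).
\]
This proves \eqref{e:modulus}. Since $v$ is continuous in time with values in $C^{1/4}$, the Schauder estimates show that $p$ is continuous. Finally,
\[
\partial_t\frac{|v_q|^2}2+\div\Big(\Big(\frac{|v_q|^2}2+p_q\Big)v_q+R_qv_q\Big)=\tr\big((\nabla v_q)R_q\big).
\]
By \eqref{e:H2} the right side is at most $3\Pi_q$ in absolute value. In case I we pass to the limit and obtain $D\in L^\infty$.

\medskip
{\bf Step 4. The implication (i)$\Rightarrow$(ii).} This is the argument of \cite{CET,IsettReg}. Let a subscript $r$ denote spatial mollification at scale $r$, and let $K_r=(v\otimes v)_r-v_r\otimes v_r$. Then $|K_r|\le C\Omega(r)^2$ and $|\nabla v_r|\le C\Omega(r)/r$. Moreover
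\[
\int|v|^2-\int|v_r|^2=\int\tr K_r,\qquad\frac d{dt}\int|v_r|^2=2\int K_r:\nabla v_r .
\]
So $|e(t)-e(t')|\le C\Omega(r)^2+Ch\,\Omega(r)^3/r$ for $|t-t'|\le h$. The choice $r=h^{3/2}$ gives (ii) with $B'=3B$.
\end{proof}

\subsection{Construction of $v'$}
It remains to prove Proposition \ref{p:iterate}. The new velocity has the form
\[
v'=v+z+w .
\]
The corrector $z$, built in Section \ref{s:corrector}, turns $R$ into a sum of rank-one stresses with disjoint supports. The field $w$, defined in Section \ref{s:waves}, consists of one wave for each of them. The energy is adjusted in Section \ref{s:energy}, and the type of $(v',R')$ is checked in Section \ref{s:conclusion}. Sections \ref{s:geometry} and \ref{s:gevrey} contain the tools.

From now on $C$ denotes absolute constants, which in particular \emph{do not depend on $\nu$}.

\section{Geometric preliminaries}\label{s:geometry}

\subsection{The geometric lemma}
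A positive matrix can be split into rank-one pieces of which only one interacts with a given shear.

\begin{lemma}\label{l:split}
Let $A\in\cN$ and let $R$ be symmetric and positive definite. Then $R=\sum_{j=1}^3a_j\otimes a_j$, where each $|a_j|^2$ lies between the extreme eigenvalues of $R$, and
\[
|a_1|\,|Aa_1|=|AR|,\qquad Aa_2=Aa_3=0 .
\]
\end{lemma}

\begin{proof}
Write $A=u\otimes n$. Take an orthonormal basis $b_1,b_2,b_3$ with $b_1$ parallel to $R^{1/2}n$, and let $a_j=R^{1/2}b_j$. Then $a_2\cdot n=a_3\cdot n=0$, so $AR=Aa_1\otimes a_1$.
\end{proof}

Small errors will be decomposed in a fixed basis. Let $\omega_4,\dots,\omega_9$ be the unit vectors $(\mathbf e_i\pm\mathbf e_{i'})/\sqrt2$, $i<i'$. The matrices $\omega_j\otimes\omega_j$ form a basis of the symmetric matrices, and their sum is $2\,\Id$. So there are linear forms $L_j$ with
\begin{equation}\label{e:basis}
M=\sum_{j=4}^9L_j(M)\,\omega_j\otimes\omega_j,\qquad L_j(\Id)=\tfrac12 .
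\end{equation}

\subsection{The profile}
Fix a cut-off $0\le\zeta\le1$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Brackets $\av\cdot$ denote the mean over periodic variables.

\begin{lemma}\label{l:profile}
For small $\eps$ there are smooth $2\pi$-periodic functions $F$, $f=F'$ and $\beta$ such that
\begin{gather*}
\av F=0,\qquad\av{f^2}=1,\qquad|Ff'|\le1+C\eps,\qquad|F|\le C,\qquad|f'|\le C\eps^{-1},\\
0\le\beta\le\eps^{-2},\qquad\av\beta=1,\qquad\beta f'=0 .
\end{gather*}
\end{lemma}

\begin{proof}
Solve
\begin{equation}\label{e:ode}
F''=-\zeta(|F|/\eps)/F,\qquad F(0)=1,\quad F'(0)=0 .
\end{equation}
Then $F'^2=2\int_{|F|}^1\zeta(s/\eps)\,ds/s$. This equals $2\log(1/|F|)$ if $|F|\ge2\eps$, and it lies between $2\log\frac1{2\eps}$ and $2\log\frac1\eps$ otherwise. Hence $F$ oscillates between $-1$ and $1$, with a period bounded above and below by absolute constants. It changes sign under translation by half a period, so $\av F=0$.

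In each period the set $\{|F|\le2\eps\}$ has length at most $C\eps$. Since $-FF''=\zeta(|F|/\eps)\in[0,1]$, we get $\av{F'^2}=\av{-FF''}\in[1-C\eps,1]$. The set $\{|F|\le\eps\}$, on which $F''=0$, contains an interval of length $\eps^{3/2}$.

Now rescale $F$ and its variable by bounded factors, so that the period is $2\pi$ and $\av{F'^2}=1$. This does not change the ratio $\sup|FF''|/\av{F'^2}$. Take for $\beta$ a fixed bump, rescaled to the above interval and normalized.
\end{proof}

\subsection{Potentials}
Let $v$ be divergence free, and let $V$ differ from $v$ by a function of time. For a vector field $\psi$ set
\begin{equation}\label{e:Sigma}
\begin{gathered}
z=\curl\curl\psi,\qquad Y=2(\div\psi)\Id-\nabla\psi-(\nabla\psi)^T,\\
\Sigma(v,V,\psi)=D_tY-(V\cdot\nabla)Y+V\otimes z+z\otimes V .
\end{gathered}
\end{equation}
We have $\div z=0$ and $\div Y=z$, and $D_t-V\cdot\nabla$ commutes with spatial derivatives. Therefore the symmetric matrix $\Sigma$ satisfies
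\begin{equation}\label{e:divSigma}
\div\Sigma(v,V,\psi)=D_tz+(\nabla v)z .
\end{equation}

\section{Gevrey estimates}\label{s:gevrey}

\subsection{The symbol $O$}
Let $\sX$ be a family of at most $C$ letters, and let $a>0$. We write $G=O_\sX(a)$, or simply $G=O(a)$, if
\[
|X_IG|\le K^{|I|+1}|I|!^2\,a\quad\text{for all words, including the empty one,}
\]
where $K=\eps^{-C}$. The symbol $O$ thus hides fixed powers of $\eps$, but not powers of $\eta=\eps^\nu$. It is used a bounded number of times, and $\nu$ is chosen afterwards, much larger than all the exponents $C$ which occur. In particular a quantity which is $O(\eta a)$ may be assumed to be smaller than $a$ times any fixed power of $\eps$.

\begin{lemma}\label{l:calculus}
The following rules hold at each point.
\begin{itemize}
\item[(a)] If $G=O(a)$ and $H=O(b)$, then $GH=O(ab)$ and $XG=O(a)$ for each letter $X$. Conversely, if $|G|\le\eps^{-C}a$ and $XG=O(a)$ for each letter, then $G=O(a)$.
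\item[(b)] Suppose that each letter $Y\in\sY$ has the form $\sum_{X\in\sX}c_{YX}X$, where the coefficients are either all $O_\sX(1)$ or all $O_\sY(1)$. Then $G=O_\sX(a)$ implies $G=O_\sY(a)$.
\item[(c)] If $G=O(1)$ and $|\phi^{(m)}(G)|\le\eps^{-C(m+1)}m!^2$ for all $m$, then $\phi(G)=O(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the Leibniz rule and $(m+1)!^2\le4^mm!^2$.

For (b), expand $Y_IG$, with $|I|=m$, into products $(X_{I_0}G)\prod_{j=1}^{m'}(Z_{I_j}c_j)$. Here the $c_j$ are coefficients, and the $Z_{I_j}$ are words in $\sX$ in the first case and in $\sY$ in the second. In both cases $m'\le m$ and $\sum_{j\ge0}|I_j|=m$. Give such a product the weight $\prod_{j\ge0}|I_j|!$. Applying one more letter multiplies the total weight by at most $\#\sX\cdot(2m+1)$, because $\sum_j(|I_j|+1)\le2m+1$. So the total weight is at most $C^mm!$. Since a single weight is at most $m!$, each product is bounded by $K^{2m+1}m!\,a$ times its weight. This proves (b).

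Part (c) is proved like the second case of (b), with $\phi^{(|I_0|)}(G)$ in place of $X_{I_0}G$ and the functions $XG$ as coefficients.
\end{proof}

For example, the functions of Lemma \ref{l:profile} are $O(1)$ with respect to differentiation in their variable. This is clear for $\beta$. For $F$, note that by \eqref{e:ode} differentiation acts on functions of $(s_1,s_2)=(F,F')$ as the field $s_2\partial_1-s_1^{-1}\zeta(|s_1|/\eps)\partial_2$, and apply (b).

\subsection{Fast variables}
We shall use functions $G(x,t,\theta_1,\theta_2,\dots)$ which are $2\pi$-periodic in finitely many extra variables. Each $\theta_r$ is eventually replaced by a given smooth phase $\vartheta_r(x,t)$. A bar denotes the total derivative
\[
\bar\partial=\partial+\sum_r(\partial\vartheta_r)\,\partial_{\theta_r},\qquad\partial\in\{\partial_t,\partial_1,\partial_2,\partial_3\}.
\]
Total derivatives commute with each other, and they become ordinary derivatives after the substitution. So \eqref{e:divSigma} holds for total derivatives, and we use $\Sigma$ in this sense.

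The letters will be the $\partial_{\theta_r}$, together with vector fields in $(x,t)$ whose coefficients do not depend on $\theta$. Estimates are uniform in $\theta$. The bound $O(a)$ is then preserved by averaging in $\theta_r$. It is also preserved by $\partial_{\theta_r}^{-1}$, the mean-zero primitive of a function with mean zero.

\begin{lemma}\label{l:osc}
Let $\theta$ be one of the fast variables. Let $\cA$ be a linear space of functions with zero mean in $\theta$, invariant under $\partial_\theta$, $\partial_\theta^{-1}$ and $\bar\nabla$. Assume that, for a constant unit vector $n$ and a number $\Lambda>0$,
\begin{equation}\label{e:fast}
\bar\nabla G=\Lambda\big(n\,\partial_\theta G+O(\eta a)\big)\quad\text{whenever }G\in\cA,\ G=O(a).
\end{equation}
\begin{itemize}
\item[(i)] If $G\in\cA$ and $G=O(a)$, then $G=\bdiv G'+O(\eta^Ja)$ for some vector field $G'$.
\item[(ii)] There is a linear operator $\RR$ on symmetric matrices with entries in $\cA$ such that $\bdiv\RR M=\bdiv M$ and
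\[
M=O(\eta^{-J}a),\quad\bdiv M=O(\Lambda a)\quad\Longrightarrow\quad\RR M=O(a).
\]
\end{itemize}
Neither construction enlarges the support in $(x,t)$.
\end{lemma}

\begin{proof}
For (i), use $J$ times the identity $G=\Lambda^{-1}\bdiv(n\,\partial_\theta^{-1}G)+O(\eta a)$, whose remainder lies in $\cA$.

For (ii), let $[n]$ be the matrix of $x\mapsto n\times x$, and let $\pi=[n][n]^T=\Id-n\otimes n$. For symmetric $P$ define $(\operatorname{inc}P)_{ij}=\sum\epsilon_{ipq}\epsilon_{jrs}\bar\partial_p\bar\partial_rP_{qs}$, where $\epsilon_{ipq}$ is the permutation symbol. This matrix is symmetric and divergence free. Set
\[
\mathcal TM=M-\Lambda^{-2}\operatorname{inc}\big(\partial_\theta^{-2}\,[n]^TM[n]\big).
\]
Suppose that $M=O(b)$ and $\bdiv M=O(\Lambda a)$. By \eqref{e:fast} we have $\mathcal TM=M-\pi M\pi+O(\eta b)$ and $\partial_\theta(Mn)=O(a+\eta b)$. Hence $Mn=O(a+\eta b)$. As $M-\pi M\pi$ is a linear function of $Mn$, we get $\mathcal TM=O(a+\eta b)$. The operator $\RR=\mathcal T^J$ has the required properties.
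\end{proof}

\section{The corrector}\label{s:corrector}

We now begin the proof of Proposition \ref{p:iterate}. Replace $(v,R)$ by
\[
\big((S\ell)^{-1}v,\ (S\ell)^{-2}R\big)(\ell x,t/S),
\]
and rescale $g$ and the parameters accordingly. We then work on a torus of side at least $2\pi$, with
\[
S=\ell=1,\qquad\tau=\eta^{-k},\qquad\delta=\eta^N,\qquad S'=\eta^{-N-2}.
\]
Put $\mu=\eta^{-2k}$. This section proves the following statement.

\begin{proposition}\label{p:corrector}
There are a divergence-free field $z$ and a locally finite family of cut-offs $0\le\tilde\chi_\iota\le1$ with pairwise disjoint compact supports. For each $\iota$ there are also a vector field $a_\iota$ supported in $\{\tilde\chi_\iota=1\}$, a function $\Phi_\iota$ defined near $\supp\tilde\chi_\iota$, and constants
\[
A_\iota\in\cN,\quad|A_\iota|\le2,\qquad|\kappa_\iota|=1,\quad A_\iota^T\kappa_\iota=0,\qquad\eps^C\sqrt\delta\le\alpha_\iota\le\eps^{-C}\sqrt\delta .
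\]
Let $\tilde v=v+z$ and $\tilde D_t=\partial_t+\tilde v\cdot\nabla$. With respect to the letters $\sY=\{\eta^{-1}\tilde D_t,\ \mu^{-1}\partial_i\}$, these objects have the following properties.
\begin{itemize}
\item[(a)] $z=O(\sqrt\delta)$, $\nabla\tilde v=O(1)$, and $(\tilde v,\sum_\iota a_\iota\otimes a_\iota+E_*)$ solves \eqref{e:ER} for some $E_*=O(\eta^J)$.
\item[(b)] On $\supp\tilde\chi_\iota$, the field $\tilde v$ differs by a function of time from a field $\tilde V_\iota=O(1)$, and
\begin{gather*}
\tilde\chi_\iota=O(1),\qquad a_\iota=O(\sqrt\delta),\qquad\nabla\tilde v=A_\iota+O(\eta),\\
\nabla\Phi_\iota=\kappa_\iota+O(\eta),\qquad a_\iota\cdot\nabla\Phi_\iota=0,\qquad\tilde D_t\Phi_\iota=O(\eta^{-7k}\delta^2).
\end{gather*}
\item[(c)] $|a_\iota|\le(1+C\eps)\alpha_\iota$ and $\alpha_\iota|A_\iota a_\iota|\le(1+C\eps)\delta$.
\item[(d)] $\fint(|\tilde v|^2+\sum_\iota|a_\iota|^2)\,dx=\cE(v,R)+\fint O(\eta^J)\,dx$.
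\end{itemize}
\end{proposition}

We use $32$ fast variables $\theta_r$ and the scales
\[
T_r=\eta^{r-33},\qquad\mu_r=\eta^{-k-40(r+1)}\qquad(0\le r\le32).
\]
Note that $T_{32}=\eta^{-1}$ and $T_0\mu_{32}\le\mu$. Until the end of Subsection \ref{ss:fixed} the letters are
\[
\sX=\{T_0D_t,\ \mu_0^{-1}\partial_i,\ \partial_{\theta_r}\}.
\]

\subsection{Boxes}
Choose $L\in[\eta^k,2\eta^k]$ such that the side of the torus is an even multiple of $L$. Consider the grid points $(x_Q,t_Q)\in(L\Z)^3\times T_0\Z$. Give each of them a colour $c\in\{1,\dots,16\}$ according to the parities of its four coordinates. Let $R_Q=R(x_Q,t_Q)$. By \eqref{e:H3} there is $A_Q=u_Q\otimes n_Q\in\cN$ with $|A_Q-\nabla v(x_Q,t_Q)|\le\eta^k$. In particular $|A_Q|\le2$ and $A_Q^2=0$.

Let $X_Q(t)$ be the trajectory of $v$ through $(x_Q,t_Q)$, and write
\begin{gather*}
s=t-t_Q,\qquad y=x-X_Q(t),\qquad\hat y=(\Id-sA_Q)y,\\
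V_Q=D_ty=v(x,t)-v(X_Q(t),t),\qquad b=V_Q-A_Qy .
\end{gather*}
These functions are considered on the tube $U_Q=\{|s|\le T_0,\ |y|\le10T_0L\}$. Fix a cut-off $0\le\varphi\le1$ which equals $1$ on $[-\frac35,\frac35]$ and is supported in $[-\frac45,\frac45]$. Set
\[
\varphi_Q=\varphi(s/T_0)\prod_{i=1}^3\varphi(\hat y_i/L).
\]
Since $y=(\Id+sA_Q)\hat y$, the conditions $|s|\le T_0$ and $|\hat y|_\infty\le L$ imply $|y|\le6T_0L$. So $\varphi_Q$ is supported in the interior of $U_Q$. We call its support the \emph{box} $Q$.

\begin{lemma}\label{l:boxes}
On $U_Q$ we have, for $0\le j\le J$,
\begin{gather}
\nabla v-A_Q=O(T_0\eta^k),\qquad R-R_Q=O(T_0\eta^k\delta),\label{e:freeze}\\
D_t^jV_Q=O(T_0L\eta^{jk}),\qquad\nabla D_t^jV_Q=O(\eta^{jk}),\qquad b=O(T_0^4L\eta^k).\label{e:V}
\end{gather}
Moreover $\varphi_Q=O(1)$, boxes of the same colour are disjoint, and the sets $\{\varphi_Q=1\}$ cover space-time.
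\end{lemma}

\begin{proof}
Each of the letters $T_0D_t$, $\mu_0^{-1}\partial_i$ is a letter of Definition \ref{d:type} times a factor at most $T_0\eta^k$. A point of $U_Q$ is reached from $(x_Q,t_Q)$ by following $X_Q$ for a time at most $T_0$, and then a segment of length at most $20T_0\eta^k$. Hence \eqref{e:H4} gives \eqref{e:freeze}.

For every $m$ we have $D_t^mV_Q=(D_t^mv)(x,t)-(D_t^mv)(X_Q(t),t)$. By \eqref{e:H4} this is bounded by $C|y|\tau^{-m}(m+1)!^2$. A word containing a spatial letter acts on $V_Q$ as it does on $v$, and $\mu_0^{-1}\le L$. This proves the first two estimates in \eqref{e:V}.

Next, $\nabla b=\nabla v-A_Q$ and $b=0$ at $y=0$, so $|b|\le\eps^{-C}T_0^2L\eta^k$. The function $\tilde b=(\Id+sA_Q)b$ satisfies $D_t\tilde b=(\Id+sA_Q)D_tV_Q$, because $A_Q^2=0$. Lemma \ref{l:calculus}(a) gives $\tilde b=O(T_0^3L\eta^k)$, and $b=(\Id-sA_Q)\tilde b$ obeys \eqref{e:V}.

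Finally, $D_t\hat y=(\Id-sA_Q)b$ and $\mu_0^{-1}\nabla\hat y=O(T_0/\mu_0)=O(L)$. So $\hat y=O(L)$ on $Q$, and $\varphi_Q=O(1)$. The same formula shows that $\hat y$ varies by less than $L/10$ along a trajectory, as long as it stays in $U_Q$. By continuity, a trajectory on which $|\hat y|_\infty\le\frac45L$ at some time with $|s|\le T_0$ stays in $U_Q$ for all such times. At time $t_Q$ we have $\hat y=x-x_Q$.

It follows that every trajectory meeting $Q$ is within $\frac9{10}L$ of $x_Q$ at time $t_Q$, in the maximum norm. This gives the disjointness. Conversely, a trajectory within $\frac12L$ of $x_Q$ at time $t_Q$ lies in $\{\varphi_Q=1\}$ for $|s|\le T_0/2$. This gives the covering.
\end{proof}

\subsection{Travelling layers}
For $1\le r\le32$ let $K_r$ be the union of the boxes whose colour is congruent to $r$ modulo $16$. Near each such box $Q$ define
\[
\vartheta_r=\mu_r\,n_Q\cdot y+t/T_r,
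\]
and extend $\vartheta_r$ smoothly in any way. Since $n_Q\cdot A_Qy=0$, \eqref{e:V} gives on $Q$
\begin{equation}\label{e:theta}
\nabla\vartheta_r=\mu_rn_Q,\qquad D_t\vartheta_r=T_r^{-1}+\mu_r\,n_Q\cdot b=T_r^{-1}+O(T_0^{-1}).
\end{equation}
Here we used $\mu_{32}T_0^4\eta^{2k}=\eta^{548}$.

Call $G(x,t,\theta)$ \emph{admissible} if, for every $r$, it does not depend on $\theta_r$ when $(x,t)\notin K_r$. Admissible functions form an algebra, closed under total derivatives and under averaging in any $\theta_r$. For such functions the values of $\vartheta_r$ off $K_r$ play no role.

Let $\cA_r$ be the space of admissible functions which do not depend on $\theta_{r+1},\dots,\theta_{32}$ and have zero mean in $\theta_r$. Its elements are supported in $K_r$. The space is invariant under total derivatives, under $\partial_{\theta_r}^{\pm1}$, and under multiplication by functions of $(x,t)$. Averaging successively in $\theta_{32},\theta_{31},\dots$, we write every admissible $G$ uniquely as
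\begin{equation}\label{e:decomp}
G=\av G+\sum_{r=1}^{32}G_r,\qquad G_r\in\cA_r .
\end{equation}
If $G=O(a)$, then so is each term. For $G\in\cA_r$ with $G=O(a)$, \eqref{e:theta} gives on each box $Q$ of $K_r$
\begin{equation}\label{e:total}
\bar\nabla G=\mu_r\big(n_Q\,\partial_{\theta_r}G+O(\eta^{40}a)\big),\qquad
\bar D_tG=T_r^{-1}\big(\partial_{\theta_r}G+O(\eta a)\big).
\end{equation}
In particular Lemma \ref{l:osc} applies on each of these boxes.

\begin{lemma}\label{l:linear}
There are linear operators $\mathcal I,\mathcal C,\mathcal K$, local in $(x,t)$, which act on admissible functions with $\av G=0$ and preserve each $\cA_r$. For $G=O(a)$ they have the following properties.
\begin{itemize}
\item[(i)] If $G$ is a scalar, then $\mathcal IG=O(T_0a)$ and $\bar D_t\mathcal IG=G+O(\eta^Ja)$.
\item[(ii)] If $G$ is a symmetric matrix, then $z=\mathcal CG$ is a sum of total curls of fields supported in single boxes, and $\mathcal KG$ is symmetric. Moreover $z=O(\mu a)$, $\mathcal KG=O(\eta a)$ and, up to a total gradient,
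\[
\bar D_tz+(\nabla v)z=\bdiv(G+\mathcal KG).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{e:decomp} we may assume that $G\in\cA_r$ and work on one box $Q$ of $K_r$. Write $\theta=\theta_r$, $n=n_Q$ and $\pi=\Id-n\otimes n$.

(i) Let $G^{0}=G$ and $G^{i+1}=G^i-T_r\bar D_t\partial_\theta^{-1}G^i$. By \eqref{e:total}, $G^i=O(\eta^ia)$. The function $\mathcal IG=T_r\sum_{i<J}\partial_\theta^{-1}G^i$ satisfies $\bar D_t\mathcal IG=G-G^J$.

(ii) Let $\psi=-T_r\mu_r^{-1}\partial_\theta^{-2}\pi Gn$ and $z=\bcurl\bcurl\psi$. By \eqref{e:total},
\[
z=T_r\mu_r\big(\pi Gn+O(\eta^{40}a)\big),\qquad\bar D_tz=\mu_r\big(\partial_\theta\pi Gn+O(\eta a)\big).
\]
The shear does not act on the main term of $z$, since $A_Q\pi=0$. With \eqref{e:freeze} and $T_r\le\eta^{-33}$ this gives
\[
(\nabla v)z=T_r\mu_r\,O(\eta^{40}a)=O(\eta\mu_ra).
\]
Also $\bdiv\big(G-(n\cdot Gn)\Id\big)=\mu_r\big(\partial_\theta\pi Gn+O(\eta a)\big)$. Consider
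\[
M=\Sigma(v,V_Q,\psi)-G+(n\cdot Gn)\Id .
\]
Its entries lie in $\cA_r$, and $M=O(\mu a)$. By \eqref{e:divSigma} and the preceding estimates, $\bdiv M=O(\eta\mu_ra)$. So $\mathcal KG:=\RR M$ is $O(\eta a)$ by Lemma \ref{l:osc}. The required identity is $\bdiv\RR M=\bdiv M$.
\end{proof}

\subsection{Cut-offs and directions}
Let $\varphi_c$ be the sum of the $\varphi_Q$ of colour $c$, and let
\[
s_c=\eps^{-2}\big(\varphi_c-\tfrac12-\tfrac14\sin\theta_c\big).
\]
For a box $Q$ of colour $c$ define
\[
\chi_Q=\mathbf 1_Q\;\zeta(s_c)\prod_{c'<c}\zeta(-s_{c'}).
\]
This function is supported in $\{\varphi_Q\ge\frac14\}$. It is smooth, admissible and $O(1)$. The $\chi_Q$ have pairwise disjoint supports in $(x,t,\theta)$.

Fix $(x,t)$. Outside a set of $\theta$ of measure at most $C\eps$ we have $|s_c|\ge2$ for all $c$. Some $s_c$ is positive, because some $\varphi_c$ equals $1$. The first such colour gives a box with $\chi_Q=1$. Hence
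\[
1-C\eps\le\Gamma:=\sum_Q\av{\chi_Q^2}\le1 .
\]

Divide the circle into nine arcs $[\theta_j^-,\theta_j^+]$, those with $j\ge2$ having length $2\pi\eps$. On the $j$-th arc let $\zeta_j(\theta)=\zeta(\eps^{-2}(\theta-\theta_j^-))\,\zeta(\eps^{-2}(\theta_j^+-\theta))$, and let $\zeta_j=0$ elsewhere. Then $\av{\zeta_1^2}\ge1-C\eps$ and $\av{\zeta_j^2}\ge\eps/2$. Our indices are the pairs $\iota=(Q,j)$ with $1\le j\le9$, and we set
\[
\chi_\iota=\Gamma^{-1/2}\chi_Q\,\zeta_j(\theta_{c+16}),\qquad\text{so that}\quad0\le\chi_\iota\le1+C\eps .
\]
Define $\tilde\chi_\iota$ by the same formulas, omitting $\Gamma^{-1/2}$ and replacing $\zeta$ by $\zeta(2\,\cdot)$ throughout. The $\tilde\chi_\iota$ still have disjoint supports, and $\tilde\chi_\iota=1$ on $\supp\chi_\iota$.

Apply Lemma \ref{l:split} to $A_Q$ and $R_Q-\eps^2\delta\,\Id$. Write the three resulting vectors as $(\gamma^0_\iota)^{1/2}\omega_\iota$ with $|\omega_\iota|=1$, for $\iota=(Q,j)$ and $j\le3$. For $j\ge4$ let $\omega_\iota=\omega_j$ and $\gamma_\iota^0=\eps^2\delta/2$. In all cases set $A_\iota=A_Q$ and $\alpha_\iota^2=\gamma^0_\iota/\av{\zeta_j^2}$. By \eqref{e:H1}, $\alpha_\iota$ has the size stated in Proposition \ref{p:corrector}. We claim that
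\begin{equation}\label{e:cost}
\alpha_\iota^2\,|A_\iota\omega_\iota|\le(1+C\eps)\delta .
\end{equation}
For $j=1$ this follows from \eqref{e:H2}, which gives
\[
|A_Q(R_Q-\eps^2\delta\,\Id)|\le(1+\eta^k\eps^{-10}+2\eps^2)\delta .
\]
For $j=2,3$ the left side of \eqref{e:cost} vanishes, and for $j\ge4$ it is at most $2\eps\delta$.

Choose a unit vector $\kappa_\iota$ orthogonal to $u_Q$ and to $\omega_\iota$. Then $A_\iota^T\kappa_\iota=0$. On $U_Q$ define
\[
\Phi^0_\iota=\sum_{i=0}^J\frac{(-s)^i}{i!}\,\kappa_\iota\cdot D_t^iy .
\]
Its material derivative telescopes to $(-s)^J\kappa_\iota\cdot D_t^JV_Q/J!$. The gradient of the term $i=1$ is $-s(\nabla v-A_Q)^T\kappa_\iota$. So Lemma \ref{l:boxes} gives
\begin{equation}\label{e:Phi0}
D_t\Phi^0_\iota=O(\eta^J),\qquad\nabla\Phi^0_\iota=\kappa_\iota+O(\eta).
\end{equation}

\subsection{Absorbing the errors}\label{ss:fixed}
Let $E=O(\eta\delta)$ be an admissible symmetric matrix, to be chosen. Put $\gamma_\iota=\gamma_\iota^0$ for $j\le3$, and
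\[
\gamma_\iota=L_j\big(\eps^2\delta\,\Id+R-R_Q+\av E\big)\qquad\text{for }j\ge4 .
\]
On $Q$ we have $\gamma_\iota=\gamma_\iota^0+O(\eta\delta)$. By \eqref{e:basis}, $\sum_j\gamma_{Q,j}\,\omega_{Q,j}\otimes\omega_{Q,j}=R+\av E$. Define
\[
W_0=\sum_\iota\frac{\chi_\iota^2\gamma_\iota}{\av{\zeta_j^2}}\,\omega_\iota\otimes\omega_\iota,\qquad H=R+E-W_0 .
\]
Since $\av{\chi_\iota^2}=\Gamma^{-1}\av{\chi_Q^2}\av{\zeta_j^2}$, we have $\av H=0$. We can therefore set
\begin{gather*}
z=\mathcal CH,\qquad\Phi_\iota=\Phi_\iota^0-\mathcal I(z\cdot\nabla\Phi_\iota^0),\qquad d_\iota=\bar\nabla\Phi_\iota\times(\omega_\iota\times\kappa_\iota),\\
W=\sum_\iota\frac{\chi_\iota^2\gamma_\iota}{\av{\zeta_j^2}}\,d_\iota\otimes d_\iota,\qquad
\mathcal F(E)=W_0-W-\mathcal KH-z\otimes z .
\end{gather*}
We have $H=O(\delta)$, and so by Lemma \ref{l:linear} and \eqref{e:Phi0}
\begin{equation}\label{e:sizes}
\begin{gathered}
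z=O(\eta^{-2k}\delta),\qquad\bar\nabla z=O(\eta^{-4k}\delta),\\
\bar\nabla(\Phi_\iota-\Phi_\iota^0)=O(\eta^{-5k}\delta),\qquad d_\iota=\omega_\iota+O(\eta).
\end{gathered}
\end{equation}
As $\delta=\eta^{50k}$, it follows that $\mathcal F(E)=O(\eta\delta)$.

Now compare two choices of $E$, both $O(\eta\delta)$, whose difference is $O(a)$. The quantities $\gamma_\iota$, $H$, $z$ and $d_\iota$ are affine in $E$. They change by $O(a)$, $O(a)$, $O(\eta^{-2k}a)$ and $O(\eta^{-5k}a)$ respectively. Hence each of $\mathcal KH$, $z\otimes z$ and $W-W_0$ changes by $O(\eta a+\eta^{-5k}\delta a)=O(\eta a)$.

The iterates $E_0=0$, $E_{i+1}=\mathcal F(E_i)$ thus satisfy $E_{i+1}-E_i=O(\eta^{i+1}\delta)$ for $i\le J$. We fix $E=E_J$ and put $E_*=\mathcal F(E)-E$. Then $E_*=O(\eta^J)$, and the definitions give
\begin{equation}\label{e:balance}
z\otimes z+W+E_*=R-H-\mathcal KH .
\end{equation}

\subsection{Proof of Proposition \ref{p:corrector}}
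Since $\gamma_\iota/\gamma_\iota^0=1+O(\eta)$ on $Q$, we may define
\begin{equation}\label{e:a}
a_\iota=\chi_\iota\big(\gamma_\iota/\av{\zeta_j^2}\big)^{1/2}d_\iota=\chi_\iota\alpha_\iota\omega_\iota+O(\eta\sqrt\delta).
\end{equation}
Then $W=\sum_\iota a_\iota\otimes a_\iota$ and $a_\iota\cdot\bar\nabla\Phi_\iota=0$. By Lemma \ref{l:linear}(i), \eqref{e:Phi0} and \eqref{e:sizes},
\[
(\bar D_t+z\cdot\bar\nabla)\Phi_\iota=z\cdot\bar\nabla(\Phi_\iota-\Phi_\iota^0)+O(\eta^J)=O(\eta^{-7k}\delta^2).
\]

We now substitute $\theta_r=\vartheta_r(x,t)$ in all these functions, keeping their names. On admissible functions, $\eta^{-1}(\bar D_t+z\cdot\bar\nabla)$ and $\mu^{-1}\bar\partial_i$ act as combinations of the letters $\sX$ with coefficients $O_\sX(1)$. This follows from \eqref{e:theta} and \eqref{e:sizes}, because the terms with $\partial_{\theta_r}$ may be dropped near a point outside $K_r$. By Lemma \ref{l:calculus}(b), every bound $O_\sX(a)$ becomes a bound $O_\sY(a)$ after the substitution.

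This proves (b), with $\tilde V_\iota=V_Q+z$, and the estimates in (a). Part (c) follows from \eqref{e:a} and \eqref{e:cost}. By Lemma \ref{l:linear}(ii) and \eqref{e:balance} we have, up to gradients,
\[
\partial_t\tilde v+\div(\tilde v\otimes\tilde v)=\div(-R+H+\mathcal KH+z\otimes z)=-\div(W+E_*),
\]
which completes (a).

For (d), the trace of \eqref{e:balance} gives
\[
|\tilde v|^2+\sum_\iota|a_\iota|^2=|v|^2+\tr R+2v\cdot z-\tr(H+\mathcal KH)-\tr E_* .
\]
The piece of $z$ which belongs to $\cA_r$ and to the box $Q$ is a curl, so its integral vanishes. In its product with $v$ we may therefore replace $v$ by $V_Q$ without changing the integral. After this replacement, $2v\cdot z-\tr(H+\mathcal KH)$ is a sum of elements of the spaces $\cA_r$, each $O(1)$. By Lemma \ref{l:osc}(i) it is a divergence up to $O(\eta^J)$. \qed

\section{The waves and the Reynolds stress}\label{s:waves}

Fix an index $\iota$ and omit it from the notation. Let
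\[
\lambda=\eps^2S'/\alpha .
\]
We use one fast variable $\xi$, with phase $\lambda\Phi$, and the letters $\sY\cup\{\partial_\xi\}$. Bars and brackets now refer to $\xi$, and $F,f,\beta$ are the functions of $\xi$ given by Lemma \ref{l:profile}.

Up to factors $\eps^{\pm C}$, $\lambda$ equals $\eta^{-3N/2-2}$ and $\lambda\delta'$ equals $\sqrt\delta$. Since $N=50k$, we get
\begin{equation}\label{e:lambda}
\lambda\tilde D_t\Phi=O(\eta),\qquad\mu\sqrt\delta\le\eta,\qquad\mu/\lambda=O(\eta\delta'/\delta).
\end{equation}
Together with $\nabla\Phi=\kappa+O(\eta)$, this shows that \eqref{e:fast} holds with $\Lambda=\lambda$ and $n=\kappa$, for functions of zero mean supported in $\supp\tilde\chi$.

\subsection{The wave}
Define
\[
\psi=-\lambda^{-2}|\nabla\Phi|^{-2}a\,\partial_\xi^{-2}f,\qquad w=\bcurl\bcurl\psi .
\]
Because $a\cdot\nabla\Phi=0$, we have $w=af+O(\sqrt\delta\mu/\lambda)$. By \eqref{e:lambda} this implies
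\begin{equation}\label{e:w}
\begin{gathered}
\bar\nabla w=\lambda f'\,a\otimes\nabla\Phi+O(\eta),\qquad\lambda\,w\cdot\nabla\Phi=O(\eta),\\
\av{w\otimes w}=a\otimes a+O(\eta\delta').
\end{gathered}
\end{equation}

\subsection{The main part of the stress}
Set
\begin{gather*}
\sigma=-\lambda^{-1}F\,Aa,\qquad G=\av{\sigma\otimes\sigma}/\delta',\\
P=\sigma\otimes\kappa+\kappa\otimes\sigma+\sigma\otimes\sigma/\delta'+\beta\,\big((\tr G)\Id-G\big).
\end{gather*}
The first two terms of $P$ will balance the lift-up force, and the third restores positivity. The last one makes the mean of $P$ isotropic. It is supported where the wave has no shear.

We have $\sigma\cdot\kappa=0$, because $A^T\kappa=0$. By Proposition \ref{p:corrector}(c), $|\sigma|\le C\eps^{-2}\delta'$. Moreover $P+\delta'\kappa\otimes\kappa\ge(\sigma+\delta'\kappa)\otimes(\sigma+\delta'\kappa)/\delta'$. Therefore
\begin{equation}\label{e:P}
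P=O(\delta'),\qquad-\delta'\,\Id\le P\le C\eps^{-6}\delta'\,\Id,\qquad P\kappa=\sigma+\beta(\tr G)\kappa .
\end{equation}
The matrix $P^\circ=P-\beta(\tr G)\Id$ has zero mean, and $P^\circ\kappa=\sigma$.

\begin{lemma}[Estimate on the error]\label{l:error}
The matrix
\[
M=\Sigma(\tilde v,\tilde V,\psi)+w\otimes w-\av{w\otimes w}+P^\circ
\]
has zero mean, and $\RR M=O(\eta\delta')$.
\end{lemma}

\begin{proof}
It is clear that $\av M=0$ and $M=O(\sqrt\delta)$. Using \eqref{e:divSigma}, \eqref{e:lambda} and \eqref{e:w}, and recalling that $\eta^{-1}\tilde D_t$ is a letter, we find
\begin{align*}
\bdiv\Sigma&=\tilde D_tw+(\lambda\tilde D_t\Phi)\,\partial_\xi w+(\nabla\tilde v)w=fAa+O(\eta\sqrt\delta),\\
\bdiv P^\circ&=\lambda\,\partial_\xi\sigma+O(\eta\lambda\delta')=-fAa+O(\eta\sqrt\delta),
\end{align*}
and
\[
\bdiv\big(w\otimes w-\av{w\otimes w}\big)=\partial_\xi\big((\lambda\,w\cdot\nabla\Phi)\,w\big)+O(\mu\delta)=O(\eta\sqrt\delta).
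\]
So $\bdiv M=O(\eta\sqrt\delta)=O(\lambda\eta\delta')$. Since $\eta^J\le\eta\delta'$, Lemma \ref{l:osc}(ii) applies with $\eta\delta'$ in place of $a$.
\end{proof}

\subsection{The maps $v'$ and $R_0'$}
We restore the indices, substitute $\xi=\lambda_\iota\Phi_\iota$, and define
\begin{align*}
v'&=\tilde v+w,\qquad w=\sum_\iota w_\iota,\\
R_0'&=3\delta'\,\Id+\sum_\iota P_\iota+E',\\
E'&=E_*+\sum_\iota\big(a_\iota\otimes a_\iota-\av{w_\iota\otimes w_\iota}-\RR M_\iota\big).
\end{align*}
Each term with index $\iota$ is supported in $\supp a_\iota$, and these sets are disjoint. By Proposition \ref{p:corrector}(a) and \eqref{e:divSigma} we have, up to gradients,
\[
\partial_tv'+\div(v'\otimes v')=\div\Big(-E_*+\sum_\iota\big(M_\iota+\av{w_\iota\otimes w_\iota}-P_\iota^\circ-a_\iota\otimes a_\iota\big)\Big).
\]
The right side is $-\div R_0'$ up to a gradient. Thus $(v',R_0')$ solves \eqref{e:ER}.

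Let $\tau',\ell'$ be the scales attached to $(\eps',S',\delta')$, and let $D_t'=\partial_t+v'\cdot\nabla$. We shall take $\bar\eps\le2^{-\nu N}$. Then \eqref{e:new} gives
\begin{equation}\label{e:scales}
\eta^{-k}\le S'\tau'\le\eps^{-1}\eta^{-k},\qquad\eta\sqrt\delta\le S'\ell'\le\eps^{-1}\eta\sqrt\delta .
\end{equation}
Our last family of letters is
\[
\sZ=\{\eta^{-1}\tau'D_t',\ \eta^{-1}\ell'\partial_i\}.
\]
Near $\supp\tilde\chi_\iota$, before the substitution, $D_t'$ and $\partial_i$ act as
\[
\tilde D_t+w_\iota\cdot\nabla+\lambda_\iota(\tilde D_t\Phi_\iota+w_\iota\cdot\nabla\Phi_\iota)\,\partial_\xi\qquad\text{and}\qquad\partial_i+\lambda_\iota(\partial_i\Phi_\iota)\,\partial_\xi .
\]
Elsewhere $D_t'=\tilde D_t$. We have $\eta^{-1}\tau'\le1$ and $\eta^{-1}\ell'\lambda_\iota=O(1)$. So by \eqref{e:lambda}, \eqref{e:w} and Lemma \ref{l:calculus}(b), all the estimates of this section and of Proposition \ref{p:corrector} hold with respect to $\sZ$. From now on $O$ means $O_\sZ$. In particular
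\begin{equation}\label{e:final}
v'-v=O(\sqrt\delta),\qquad R_0'=O(\delta'),\qquad E'=O(\eta\delta').
\end{equation}
By \eqref{e:P} we also have
\begin{equation}\label{e:R0}
\delta'\,\Id\le R_0'\le C\eps^{-6}\delta'\,\Id .
\end{equation}

\section{Estimates on the energy}\label{s:energy}

Since $\frac d{dt}\fint G\,dx=\fint D_t'G\,dx$, the spatial mean of a function which is $O(a)$ is again $O(a)$. Each $w_\iota$ has integral zero, so
\[
\fint|v'|^2=\fint|\tilde v|^2+\sum_\iota\fint\av{|w_\iota|^2}+\sum_\iota\fint\big(2\tilde V_\iota\cdot w_\iota+|w_\iota|^2-\av{|w_\iota|^2}\big).
\]
The last sum is $O(\eta^J)$, by Lemma \ref{l:osc}(i) and the disjointness of the supports. With \eqref{e:w} and Proposition \ref{p:corrector}(d) we obtain
\begin{equation}\label{e:en}
\cE(v',R_0')=\cE(v,R)+\fint\tr R_0'\,dx+O(\eta\delta').
\end{equation}

The missing energy is added as an isotropic stress, in the places where there is no strong shear. Let
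\[
\Xi=1+\sum_\iota\tilde\chi_\iota\big(\beta(\lambda_\iota\Phi_\iota)-1\big).
\]
Then $0\le\Xi\le\eps^{-2}$ and $\Xi=O(1)$. By Lemma \ref{l:osc}(i), $\fint\Xi\,dx=1+O(\eta)$. Define
\[
\varrho(t)=\frac{\cE(v,R)+\eps^{-7}\delta'+g-\cE(v',R_0')}{3\fint\Xi\,dx},\qquad R'=R_0'+\varrho\,\Xi\,\Id .
\]
The added term only changes the pressure. So $(v',R')$ solves \eqref{e:ER}, and it satisfies the energy identity in \eqref{e:step}. By \eqref{e:g} and \eqref{e:scales} we have $|g|\le\delta'$ and $g=O(\delta')$. Together with \eqref{e:final}, \eqref{e:R0} and \eqref{e:en}, this gives
\begin{equation}\label{e:rho}
0\le\varrho\le\eps^{-7}\delta',\qquad\varrho=O(\delta'),\qquad R'=O(\delta').
\end{equation}

\section{Conclusion: Proof of Proposition \ref{p:iterate}}\label{s:conclusion}

The bound $|v'-v|\le\eta^{-1}\sqrt\delta$ follows from \eqref{e:final}, and $\ell'\le\ell$ follows from \eqref{e:scales}. We check the four conditions of Definition \ref{d:type}.

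\medskip
{\bf The size of the stress.} By \eqref{e:R0} and \eqref{e:rho},
\[
\delta'\,\Id\le R'\le(C\eps^{-6}+\eps^{-9})\delta'\,\Id\le(\eps')^{-10}\delta'\,\Id .
\]

{\bf The distance to the shears.} By \eqref{e:w},
\begin{equation}\label{e:grad}
\nabla v'=\sum_\iota\lambda_\iota f'(\lambda_\iota\Phi_\iota)\,a_\iota\otimes\nabla\Phi_\iota+O(1).
\end{equation}
At each point at most one term of the sum is nonzero, and it belongs to $\cN$ because $a_\iota\cdot\nabla\Phi_\iota=0$. Hence $\operatorname{dist}(\nabla v',\cN)\le\eta^{-1}\le1/\tau'$.

\medskip
{\bf The flux.} Where the sum in \eqref{e:grad} vanishes, $|(\nabla v')R'|\le\eps^{-C}\delta'\le\delta$. Consider a point where its term with index $\iota$ does not vanish, and omit the index. There $\tilde\chi=1$ and $f'\ne0$, so $\beta=0$ and $\Xi=0$. By \eqref{e:P} and \eqref{e:final},
\[
|R'\nabla\Phi-\sigma|\le3\delta'+\eps^{-C}\eta\delta'\le4\delta' .
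\]
Also $\lambda|f'||a|\le C\eps S'$, by the choice of $\lambda$. Using Lemma \ref{l:profile}, Proposition \ref{p:corrector}(c) and $S'\delta'\le2\delta$, we conclude that
\begin{align*}
|(\nabla v')R'|&\le\lambda|f'||a|\,\big(|\sigma|+4\delta'\big)+\eps^{-C}\delta'\\
&\le|Ff'|\,|a|\,|Aa|+C\eps\delta\ \le\ (1+C\eps)\delta .
\end{align*}
We take this last constant as $C_0$. Then $|(\nabla v')R'|\le S'\delta'$ by \eqref{e:new}. In particular $|\nabla v'|\le S'$.

\medskip
{\bf The derivatives.} The letters $\tau'D_t'$, $\ell'\partial_i$ are those of $\sZ$ multiplied by $\eta$. By \eqref{e:rho}, a word of length $m\ge1$ in them satisfies
\[
|X_IR'|\le\eta^m\eps^{-C(m+1)}m!^2\,\delta'\le m!^2\,\delta' .
\]

For the velocity, fix a point $(x_0,t_0)$. Let $X(t)$ be the trajectory of $v$ through it, and let $U=v-v(X(t),t)$. At $(x_0,t_0)$ we have $D_t^jU=0$ for all $j\ge0$. So by \eqref{e:H4}, at this point $U$ is $O(\sqrt\delta)$ with respect to the letters $D_t$ and $\sqrt\delta\,\partial_i$. Since
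\[
D_t'=D_t+\delta^{-1/2}(v'-v)\cdot\sqrt\delta\,\nabla,
\]
the letters $\sZ$ are combinations of these, with coefficients which are $O_\sZ(1)$ by \eqref{e:scales} and \eqref{e:final}. The second case of Lemma \ref{l:calculus}(b) shows that $U+(v'-v)=O_\sZ(\sqrt\delta)$ at $(x_0,t_0)$.

A word containing a spatial letter annihilates functions of time, so it acts on $v'$ as on $U+(v'-v)$. For such a word of length $m\ge2$ in $\tau'D_t'$, $\ell'\partial_i$ we get
\[
|X_Iv'|\le\eta^m\eps^{-C(m+1)}m!^2\sqrt\delta\le m!^2\,\eta\sqrt\delta\le m!^2\,S'\ell' .
\]
For $m=1$ the required bound follows from $|\nabla v'|\le S'$.

\medskip
Each iteration in the construction has at most $J+1$ steps, and $J$ does not depend on $\nu$. So only finitely many constants $C$ have occurred, none of them depending on $\nu$. We choose $\nu$ large in terms of these constants, and then $\bar\eps\le2^{-\nu N}$ small. Undoing the rescaling completes the proof. \qed

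\end{document}
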